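# Tight Bounds for Randomized Higher-Order Methods on Linear Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lower bounds for higher-order convex optimization are proved on black-box functions, and do not apply to the linear models on which Newton-type methods are run. We prove lower bounds for such a model, $\ell_\infty$ regression with $d$ variables and $\mathrm{poly}(d)$ data points. A randomized method of any fixed order needs $\tilde\Omega(d^{1/4})$ iterations to get within a factor 2 of the optimum. This holds even if it stores all residuals, reweights the data arbitrarily, solves Newton systems to high accuracy, and reads a small fraction of the data points at will. We give a matching algorithm in this model, improving on $\tilde O(d^{1/3})$. For additive error $\varepsilon$, the dimension-free complexity is $\tilde\Theta(\varepsilon^{-1/2})$. It follows that linear programming requires $\tilde\Omega(d^{1/4})$ linear system solves, even with randomization and unlimited memory.

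## 1 Introduction

The promise of Newton's method and its higher-order relatives is an iteration count that depends on neither the dimension nor the conditioning. Agarwal and Hazan [AH18] showed that this promise fails for smooth convex functions given as black boxes. The optimal rates in that setting are now known [ASS19, GKNS21].

In applications, however, these methods are run on linear models, whose objective depends on $x$ only through $Ax$ for a data matrix $A$. Here a method can do much more than differentiate one fixed function. It sees a residual for every data point, chooses its own weights, and can probe the data with random vectors. These abilities are useful: the interior point method of Lee and Sidford [LS19] relies on all three. The black-box bounds leave open whether they could bring the iteration count down to polylogarithmic.

We show that they cannot. Let $A\in\mathbb R^{n\times d}$ be unknown, with rows $a_1,\dots,a_n$, and let $b\in\mathbb R^n$ be known. The goal is to minimize
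$$F(x)=\|Ax-b\|_\infty .$$
There are two basic queries.

- An *evaluation query* at $x\in\mathbb R^d$ returns $Ax$.
- A *gradient query* at $y\in\mathbb R^n$ returns $A^\top y$. This gives the gradient of any loss $\sum_i\phi_i(\langle a_i,x\rangle)$. With $y=e_i$ it reads row $i$.

We count evaluation queries, and allow $n^{9/10}$ adaptive gradient queries for free. Some cap is needed, since $n$ of them reveal $A$. A *batch* is a set of evaluation queries chosen before any of them is answered. Algorithms are randomized, must succeed with probability $2/3$, and have unlimited memory and computation. The notation $\tilde O,\tilde\Omega,\tilde\Theta$ hides powers of $\log n$.

**Theorem 1.1.** *There is an absolute constant $C$ such that the following hold for small $\varepsilon$ and large $d$.*

*(a) Let $\varepsilon^{-C}\le n\le\exp(\varepsilon^{-1/2})$. Suppose the rows have norm at most 1 and the dimension is arbitrary. Finding $x$ with $F(x)\le\min_{\|u\|\le1}F(u)+\varepsilon$ takes $\tilde\Theta(\varepsilon^{-1/2})$ evaluation queries. If only $R$ batches are allowed, where $C\log(1/\varepsilon)\le R\le\varepsilon^{-1/2}$, it takes $\tilde\Theta(\varepsilon^{-2}R^{-3})$ queries.*

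*(b) Let $d^C\le n\le\exp(\sqrt d)$. For arbitrary $A$, finding $x$ with $F(x)\le2\min_uF(u)$ takes $\tilde\Theta(d^{1/4})$ evaluation queries.*

Higher-order information does not change the answer. Call a symmetric $j$-linear form $\mathcal T$ *$\delta$-accurate* for weights $w\in\mathbb R^n$ if
$$\Big|\mathcal T[h,\dots,h]-\sum_iw_i\langle a_i,h\rangle^j\Big|\le\delta\sum_i|w_i|\,|\langle a_i,h\rangle|^j\qquad\text{for all }h .$$
The $j$-th derivative of every loss $\sum_i\phi_i(\langle a_i,x\rangle)$ has the form $\sum_iw_ia_i^{\otimes j}$. One iteration of a *$k$-th order method* may use all of the following:

1. one evaluation query and up to $n^{3/4}$ adaptive gradient queries;
2. one $\delta$-accurate form of order $j\le k$, for weights of its choice;
3. one solution of $Hx=g$ with relative error $2^{-L}$ in the $H$-norm, where $H=A^\top\mathrm{diag}(w)A+J\succ0$, and the method chooses $w\ge0$, $J\succeq0$ and $g$.

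The method must work with every oracle that meets these accuracy guarantees.

**Theorem 1.2.** *Fix integers $k,p\ge1$. Let $\delta=d^{-p}$ and $n=d^{C(k+p)}$, and let $L\ge1$. Every randomized $k$-th order method that approximates $\ell_\infty$ regression within a factor 2 needs $\Omega\big(d^{1/4}/(L+\log n)\big)$ iterations. Conversely, $\tilde O(d^{1/4})$ iterations suffice, using only item 1.*

Since $\ell_\infty$ regression is a linear program in $d+1$ variables, the lower bound applies to linear programming. It does not require the method to follow a central path, stay feasible or use any particular barrier.

**Comparison to existing bounds.** Ball acceleration solves problem (a) with $\tilde O(\varepsilon^{-2/3})$ linear systems [CJJ+20], and problem (b) with $\tilde O(d^{1/3})$ [JLS22]. Linear programs can be solved to inverse polynomial accuracy with $\tilde O(\sqrt d)$ systems [LS19]. We know of no published polynomial lower bound on the number of such solves that holds for all randomized algorithms.

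Our results have three limits. First, tightness relies on free gradient queries. If each one costs an iteration, the lower bounds stand, but we do not close the gap to the upper bounds just quoted. Second, the lower bounds need $n$ to be a large polynomial in $d$, and do not cover tensors or solves of infinite precision. Third, our algorithm saves queries, and we claim no improvement in running time.

### 1.1 Related work

Lower bounds for interior point methods have concentrated on algorithms that track a central path [TY96, DNT08, ABGJ18, AGV22]. Our bound makes no such restriction.

The closest oracle bounds concern matrix games. Kornowski and Shamir [KS25] prove that deterministic algorithms need $\Omega(\varepsilon^{-2/3})$ matrix-vector products for linear separability, when products with both $A$ and $A^\top$ are charged. Karmarkar, O'Carroll and Sidford [KOS26] attain this rate up to logarithms. Clarkson, Hazan and Woodruff [CHW12] study access to single entries. Carmon et al. [CJJS21] prove lower bounds for the maximum of many nonlinear losses.

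Chains of hidden random directions are a standard device [Nem94, WS16, AH18]. Gaussian conditioning and $\chi^2$ estimates for adaptive matrix-vector queries appear in [SER18, BHSW20].

Our algorithm combines known ingredients. These are the $r^{-2/3}$ rate for minimization over balls of radius $r$ [CJJ+20], rejection sampling from a softmax [ACJ+21], and sketches that track a matrix-vector product [CJJS24]. Section 6 uses the uniform sampling argument of [CLM+15], sensitivity sampling [LS10], and the ellipsoid iteration of [CCLY19].

### 1.2 Overview of Techniques

We start from constraints that pass a large value along a chain of $T$ hidden directions. Written down plainly, these constraints are easy to find. Consecutive ones are strongly correlated, and a few random evaluation queries expose such correlations.

We therefore add Gaussian noise to every row, and place the chain among many rows of pure noise. Each link is repeated on $O(d)$ rows, so that a solution cannot escape it by exploiting the noise in a single row.

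Two requirements then compete. With unit noise, the links need strength about $T^{3/2}$, or the optimum would violate the noise rows. But $Q$ random queries detect a link of strength $\theta$ once $\theta^2Q/d$ is large. Both requirements can be met when $QT^3\lesssim d$. We show that in this regime each batch uncovers at most one link.

The algorithm meets the same threshold from the other side. One sketch with $S$ columns predicts all residuals within distance about $\varepsilon\sqrt S$ of the span of the points evaluated so far. Row reads then let us minimize over this whole neighborhood. About $(\varepsilon\sqrt S)^{-2/3}$ enlargements of the span suffice.

### 1.3 Organization of the paper

Section 2 shows how to hide one row in Gaussian noise. Section 3 constructs the hard instance, and Section 4 proves the lower bounds of Theorem 1.1. Section 5 gives the algorithm. Section 6 treats higher-order queries and completes both theorems.

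## 2 Preliminaries

### 2.1 Notation

We write $\|\cdot\|$ for the Euclidean norm, $P_Z$ for the orthogonal projection onto a subspace $Z$, and $P_Z^\perp=I-P_Z$. Total variation distance is denoted $\mathrm{TV}$, and logarithms are natural. We use three standard facts.

- **(G1)** The singular values of an $m\times l$ standard Gaussian matrix, $m\ge l$, lie within $\sqrt l+t$ of $\sqrt m$, except with probability $2e^{-t^2/2}$.
- **(G2)** If $g\sim N(0,I_m)$, then $\Pr(\|g\|>2\sqrt m)\le e^{-m/2}$ and $\Pr(\|g\|^2>100m)\le e^{-24m}$.
- **(G3)** Let $\Gamma\in\mathbb R^{d\times S}$ have independent $N(0,1/S)$ entries. For fixed $a,h$ and $t\in(0,1)$, we have $|\langle\Gamma^\top a,\Gamma^\top h\rangle-\langle a,h\rangle|\le t\|a\|\|h\|$, except with probability $4e^{-St^2/8}$.

### 2.2 Hiding a row

By Gram–Schmidt, we may assume that the evaluation queries are orthonormal, and likewise the gradient queries. This preserves the batches.

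Define *noisy access* to a matrix $M$ as follows. An evaluation query $z$ returns $Mz+\xi$, and a gradient query $y$ returns $M^\top y+\xi'$. The vectors $\xi,\xi'$ are standard Gaussian and fresh for every query.

**Lemma 2.1.** *Let $G$ be a standard Gaussian matrix. Exact access to $M+G$ can be simulated by noisy access to $M$, query for query, without knowledge of $M$.*

*Proof.* Put $A=M+G$, and let $Z$ and $Y$ be the spans of the evaluation and gradient queries answered so far. The answers reveal $GP_Z$ and $P_YG$. By induction on the queries, $P_Y^\perp GP_Z^\perp$ retains its original Gaussian law given the past.

For a new unit query $z\perp Z$, the vector $P_YAz$ is known from earlier answers. The remainder $P_Y^\perp Az$ has the conditional law of $P_Y^\perp(Mz+\xi)$. Gradient queries are symmetric. ∎

The next lemma holds even though every evaluation query returns a number for every row.

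**Lemma 2.2.** *Fix $M\in\mathbb R^{n\times d}$ and $\mu\in\mathbb R^d$. Consider an algorithm with noisy access that makes at most $K$ gradient queries, and whose evaluation queries always satisfy $\sum_t\langle\mu,z_t\rangle^2\le\ell$. Compare its transcript on $M$ with its transcript on $M+e_i\mu^\top$, where $i\in[n]$ is uniformly random. Their laws are within total variation distance*
$$\frac12\Big(\frac{e^\ell}{n}\Big)^{1/2}+\frac{\|\mu\|}{2}\Big(\frac{e^\ell K}{n}\Big)^{1/4}.$$

*Proof.* Let $\mathbb P$ be the law on $M$, and $\mathbb P_i$ the law on $M+e_i\mu^\top$. Let $\mathbb P_i'$ be the intermediate law in which only the evaluation queries see the added row.

Put $\beta_t=\langle\mu,z_t\rangle$, and let $\xi_t$ be the answer to $z_t$ minus $Mz_t$. The density of $\mathbb P_i'$ with respect to $\mathbb P$ is
$$\Lambda_i=\prod_t\exp\big(\beta_t\xi_{t,i}-\beta_t^2/2\big).$$
Each $\beta_t$ is determined before $\xi_t$ is drawn. Hence, under $\mathbb P$, the products $\Lambda_i\Lambda_{i'}$ for $i\ne i'$, and $\Lambda_i^2\exp(-\sum_t\beta_t^2)$, are terminal values of martingales of mean 1. So $\mathbb E\Lambda_i^2\le e^\ell$ and
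$$\mathbb E\Big(\frac1n\sum_i\Lambda_i-1\Big)^2\le\frac{e^\ell}{n}.$$
The first term of the lemma therefore bounds $\mathrm{TV}(\mathbb P,\frac1n\sum_i\mathbb P_i')$.

Next let $Y_i=\sum_ty_{t,i}^2$, summed over the gradient queries. Orthonormality gives $Y_i\le1$ and $\sum_iY_i\le K$. By the chain rule for relative entropy and Cauchy–Schwarz,
$$\frac1n\sum_i\mathrm{KL}(\mathbb P_i'\,\|\,\mathbb P_i)=\frac{\|\mu\|^2}{2}\cdot\frac1n\sum_i\mathbb E[\Lambda_iY_i]\le\frac{\|\mu\|^2}{2}\Big(\frac{e^\ell K}{n}\Big)^{1/2}.$$
Pinsker's inequality and Jensen's inequality give the second term. ∎

## 3 Construction of the hard instance

Let $c>0$ be a sufficiently small absolute constant. Fix integers satisfying
$$1\le R\le Q,\qquad QR^3\le cd,\qquad d^{320}\le n\le e^{\sqrt d}.\tag{3.1}$$
These imply $R\le d^{1/4}$ and $d\ge1/c$. So any quantity that is $o(1)$ as $d\to\infty$ can be made small by the choice of $c$. Set
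$$T=R+1,\qquad B=64d,\qquad\lambda=2\sqrt{\log n},\qquad\kappa=\frac1{2\sqrt{T+1}},\qquad\theta=\frac{6(T+1)\lambda}{\kappa}.$$
Then $\theta^2=576(T+1)^3\log n$. Since $T+1\le3R$, a small enough $c$ ensures
$$\ell\triangleq\frac{400\,\theta^2Q}{d}\le\frac{\log n}{20}.\tag{3.2}$$

Draw $v_0,\dots,v_T$ independently from $N(0,I_d/d)$, and let $V$ be the matrix with these columns. Define the *links*
$$\mu_0=\theta v_0,\qquad\mu_j=\theta(v_j-v_{j-1})\quad(1\le j\le T).$$
Link $j$ is assigned a *group* of $B$ row indices $i(j,1),\dots,i(j,B)$. For $j=0$ take $i(0,l)=l$. All other indices are independent and uniform in $[n]$. For $0\le r\le T$ put
$$M_r=\sum_{j=0}^r\sum_{l=1}^Be_{i(j,l)}\mu_j^\top.$$
With $G$ an independent $n\times d$ standard Gaussian matrix, the instance is
$$A=M_T+G,\qquad b=\theta\kappa\sum_{l=1}^Be_l.$$
Finally, let $x^\star=\kappa V(V^\top V)^{-1}\mathbf 1$, so that $\langle v_j,x^\star\rangle=\kappa$ for every $j$.

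**Observation 3.1.** *With probability $1-o(1)$, the following event $\mathcal E$ holds.*

1. *All the indices $i(j,l)$ are distinct.*
2. *The singular values of $V$ lie in $[1/2,2]$. In particular $\|x^\star\|\le1$.*
3. *Every row of $G$ has norm at most $2\sqrt d$, and the average $\bar g_j$ of its rows in group $j$ has norm at most $1/4$, for every $j$.*
4. *The rows of $G$ outside all groups form a matrix with smallest singular value at least $\sqrt n/2$.*
5. $\|Gx^\star\|_\infty\le\lambda$.

Item 1 fails with probability at most $((T+1)B)^2/n$. Items 2 and 4 follow from (G1). Item 3 follows from (G2) and a union bound, using $n\le e^{\sqrt d}$ and $B=64d$. Since $x^\star$ is independent of $G$, item 5 fails with probability at most $2ne^{-\lambda^2/2}=2/n$ when item 2 holds.

**Observation 3.2.** *On $\mathcal E$, we have $F(x^\star)\le\lambda$, and every row of $A$ has norm at most $3\sqrt{d\log n}$.*

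Indeed, $M_Tx^\star=b$, so $F(x^\star)=\|Gx^\star\|_\infty$. Each row has norm at most $2\sqrt d+4\theta$, and (3.2) gives $4\theta\le\sqrt{d\log n}$.

The following lemma says that a good solution must point along the end of the chain.

**Lemma 3.3.** *On $\mathcal E$, every $x$ with $F(x)\le2\lambda$ is nonzero and satisfies*
$$\frac{\langle v_T,x\rangle}{\|x\|}\ge\frac1{32\sqrt{(T+1)\log n}}.\tag{3.3}$$

*Proof.* The rows outside all groups have residuals of size at most $2\lambda$. By item 4, $\frac{\sqrt n}{2}\|x\|\le2\lambda\sqrt n$, so $\|x\|\le4\lambda$. Item 3 then gives $|\langle\bar g_j,x\rangle|\le\lambda$. Averaging the residuals within each group yields
$$|\langle\mu_0,x\rangle-\theta\kappa|\le3\lambda,\qquad|\langle\mu_j,x\rangle|\le3\lambda\quad(1\le j\le T).$$
The links sum to $\theta v_T$. Therefore $|\theta\langle v_T,x\rangle-\theta\kappa|\le3(T+1)\lambda=\theta\kappa/2$. So $\langle v_T,x\rangle\ge\kappa/2$, and the ratio in (3.3) is at least $\kappa/(8\lambda)$. ∎

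## 4 Main Theorem and Proof

**Theorem 4.1.** *Assume (3.1), and let $\gamma=2/(3\sqrt d)$. Consider any randomized algorithm that makes at most $Q$ evaluation queries in at most $R$ batches, and at most $n^{9/10}$ gradient queries. There is an instance with rows of norm at most 1 and*
$$\min_{\|u\|\le1}F(u)\le\gamma$$
*on which the output $x$ satisfies $F(x)>2\gamma$ with probability at least $9/10$.*

We first deduce the lower bounds announced in the introduction.

*Proof of Theorem 1.1, lower bounds.* We may assume $1\le R\le Q$, since empty batches can be dropped and a dummy query can be added.

For (b), a factor 2 approximation has $F(x)\le2\gamma$. So Theorem 4.1 forces $Q^4\ge QR^3>cd$.

For (a), take $d=\lfloor1/(4\varepsilon^2)\rfloor$. Then $\varepsilon\le\gamma$, and $n$ lies in the range (3.1). An $\varepsilon$-solution again has $F(x)\le2\gamma$. Hence $QR^3=\Omega(\varepsilon^{-2})$, and in particular $Q=\Omega(\varepsilon^{-1/2})$. ∎

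*Proof of Theorem 4.1.* Run the algorithm on the instance of Section 3, with $A$ and $b$ divided by $3\sqrt{d\log n}$. This scaling turns $\lambda$ into $\gamma$, and we work in the unscaled units. By Observation 3.2, the instance has the required properties on $\mathcal E$. By Lemma 3.3, it remains to show that the output rarely satisfies (3.3).

That event depends only on $V$ and the output. So by Lemma 2.1 we may suppose that the algorithm has noisy access to $M_T$.

For $r<R$, let $\tau_r$ be the transcript, including the random seed, up to the moment when batch $r+1$ has been chosen but not answered. Let $\tau_R$ be the full transcript. Let $\Delta_r$ be the total variation distance between the laws of $(V,\tau_r)$ under noisy access to $M_r$ and to $M_{r+1}$.

**Claim 4.2.** *With $\Delta_{-1}=0$, we have $\Delta_r\le\Delta_{r-1}+64d^{-2}+2e^{-24Q}$ for $0\le r\le R$.*

Summing, and using $R\le Q$ and $R\le d^{1/4}$, gives $\Delta_R\le1/100+o(1)$.

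The matrix $M_R$ does not involve $v_T$. Under noisy access to $M_R$, the output is therefore independent of $v_T$. By Chebyshev's inequality, it then satisfies (3.3) with probability at most
$$\frac{1024(T+1)\log n}{d}=O(d^{-1/4}).$$
Under $M_T=M_{R+1}$ this probability is larger by at most $\Delta_R$.

Thus, with probability at least $9/10$, the event $\mathcal E$ holds and $F(x)>2\lambda$. Averaging over instances yields a single instance as claimed. ∎

*Proof of Claim 4.2.* Let $Z_r$ be the span of the first $r$ batches. It has dimension at most $Q$, and for $r\ge1$ it is determined by $\tau_{r-1}$. Call the run *exposed* if $\|P_{Z_r}\mu_{r+1}\|^2>\ell$.

We first bound the probability of exposure under $M_r$. It is zero for $r=0$. For $r\ge1$, consider noisy access to $M_{r-1}$. There $\tau_{r-1}$ is independent of $(v_r,v_{r+1})$. By (G2), except with probability $2e^{-24Q}$, both vectors have projections onto $Z_r$ of squared norm at most $100Q/d$. In that case
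$$\|P_{Z_r}\mu_{r+1}\|^2\le400\theta^2Q/d=\ell.$$
Exposure is a function of $(V,\tau_{r-1})$. So its probability under $M_r$ is at most $2e^{-24Q}+\Delta_{r-1}$.

Now condition on $V$. Modify the algorithm so that it stops at $\tau_r$, and halts earlier if its next batch would make $\sum_t\langle\mu_{r+1},z_t\rangle^2$ exceed $\ell$. It halts early exactly on exposed runs. Hence $\Delta_r$ is at most the probability of exposure under $M_r$, plus the corresponding distance for the modified algorithm.

Pass from $M_r$ to $M_{r+1}$ by adding the $B$ copies of $\mu_{r+1}$ one at a time. At each step, condition on the earlier indices and apply Lemma 2.2, with $e^\ell\le n^{1/20}$ and $K=n^{9/10}$. We have $\mathbb E\|\mu_{r+1}\|\le\sqrt2\,\theta$, and $\theta\le d^{3/4}$ by (3.1) and (3.2). After averaging over $V$, each step costs at most
$$(1+\theta)\,n^{-1/80}\le d\cdot d^{-4}.$$
The $B=64d$ steps cost at most $64d^{-2}$ in total. ∎

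## 5 A Matching Algorithm

We treat the more general objective $F(x)=\max_i(\langle a_i,x\rangle-b_i)$. Listing every row with both signs recovers $\ell_\infty$ regression.

**Theorem 5.1.** *Let $\|a_i\|\le1$ for all $i$, let $n\ge2$, and let $0<\varepsilon\le r\le1$. Put $T=\lceil11r^{-2/3}\log(4/\varepsilon)\rceil$. There is a randomized algorithm that, with probability at least $4/5$, finds $x$ with $F(x)\le\min_{\|u\|\le1}F(u)+\varepsilon$. It uses*

- *one batch of $O\big(r^2\varepsilon^{-2}\log^2n\,\log(n/\varepsilon)\big)$ evaluation queries,*
- *$T-1$ further evaluation queries, and*
- *$O(\varepsilon^{-6}\log^3(4/\varepsilon))$ row reads.*

*Proof of Theorem 1.1(a), upper bounds.* Given $R$, take $r=(12\log(4/\varepsilon)/R)^{3/2}$, which lies in $[\varepsilon,1]$. Then $T\le R$, and the number of evaluation queries is $\tilde O(\varepsilon^{-2}R^{-3}+R)$. The first term dominates for $R\le\varepsilon^{-1/2}$. The row reads number fewer than $n^{9/10}$. Taking $R=\lfloor\varepsilon^{-1/2}\rfloor$ gives $\tilde O(\varepsilon^{-1/2})$ queries. ∎

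*Proof of Theorem 5.1.* Let $u$ minimize $F$ over the unit ball. Put $\eta=\varepsilon/(4\log n)$ and
$$f(x)=\eta\log\sum_i\exp\Big(\frac{\langle a_i,x\rangle-b_i}{\eta}\Big)+\frac\varepsilon4\|x\|^2.$$
We have $F\le f$ everywhere and $f(u)\le F(u)+\varepsilon/2$. So it suffices to find $x$ with $f(x)\le f(u)+\varepsilon/2$.

The function $f$ is $(\varepsilon/2)$-strongly convex. Its gradient is $\mathbb E_{i\sim\pi(x)}[a_i]+\frac\varepsilon2x$, where $\pi_i(x)\propto\exp((\langle a_i,x\rangle-b_i)/\eta)$. For a subspace $Z$, define the *tube*
$$\mathcal C(Z)=\{x:\|P_Z^\perp x\|\le r\}.$$

**Outer loop.** Start with $Z_1=\{0\}$. In step $t=1,\dots,T$, compute an approximate minimizer $x_t$ of $f$ over $\mathcal C(Z_t)$. If $t<T$, evaluate $Ax_t$ and set $Z_{t+1}=Z_t+\mathrm{span}(x_t)$. Output $x_T$. Note that $A$ is known on $Z_t$ during step $t$.

Let $x_t^\circ$ be the exact minimizer over $\mathcal C(Z_t)$, and put $\xi=\varepsilon r^2/(48T)$.

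**Claim 5.2.** *If $f(x_t)\le f(x_t^\circ)+\xi$ for all $t$, then $f(x_T)\le f(u)+\varepsilon/2$.*

**Inner loop.** Since $0\in\mathcal C(Z_t)$, we have $\langle\nabla f(x_t^\circ),x_t^\circ\rangle\le0$, and so $\|x_t^\circ\|\le2/\varepsilon$. Run projected stochastic gradient descent on $\mathcal C(Z_t)\cap\{\|x\|\le2/\varepsilon\}$. Use the estimates $a_i+\frac\varepsilon2x$ with $i\sim\pi(x)$, which have norm at most 2.

We use the following guarantee [LSB12]. For an $\alpha$-strongly convex function and unbiased gradient estimates of norm at most $D$, a run of $N$ steps returns a feasible point with expected error at most $2D^2/(\alpha(N+1))$.

Take $N=\lceil320T/(\varepsilon\xi)\rceil$. The expected error is then at most $\xi/(20T)$. By Markov's inequality, the hypothesis of Claim 5.2 holds with probability at least $19/20$. Call this run, with exact samples from $\pi(x)$, the *ideal run*.

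**Claim 5.3.** *One initial batch of $S=\lceil8(r/\eta)^2\log(80nTN)\rceil$ evaluation queries and $O(TN)$ row reads suffice to reproduce the ideal run, except with probability $1/10$.*

Since $TN=O(\varepsilon^{-2}r^{-4}\log^3(4/\varepsilon))$, the two claims prove the theorem. ∎

*Proof of Claim 5.2.* Put $\delta_t=f(x_t^\circ)-f(u)$. The tubes grow, so $\delta_t$ is nonincreasing. Also $\delta_1\le f(0)-f(u)\le1$, because the first term of $f$ is 1-Lipschitz. If $\delta_T\le\varepsilon/4$ we are done, so suppose that $\delta_t>\varepsilon/4$ for all $t$.

Then $x_t^\circ$ is not a global minimizer, and it lies on the boundary of its tube. Hence $\nabla f(x_t^\circ)=-\nu_tq_t$, where $\nu_t>0$ and $q_t=P_{Z_t}^\perp x_t^\circ/r$ is a unit vector. For $t\ge2$ we have $x_{t-1}\in Z_t$, so convexity gives
$$f(x_{t-1})\ge f(x_t^\circ)+\nu_tr,\qquad\delta_t\le\nu_t\langle q_t,u\rangle.$$
In particular $\langle q_t,u\rangle>0$, and
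$$\delta_{t-1}+\xi\ge\delta_t\Big(1+\frac r{\langle q_t,u\rangle}\Big).\tag{5.1}$$

The vectors $q_t'=P_{Z_t}^\perp x_t/r$ are mutually orthogonal and have norm at most 1. So $\sum_t\langle q_t',u\rangle^2\le1$. By strong convexity,
$$\|q_t'-q_t\|\le\frac{2\sqrt{\xi/\varepsilon}}{r}\le\frac1{\sqrt T}.$$
Therefore at least $3T/4-1\ge T/2$ indices $t\ge2$ have $\langle q_t,u\rangle\le3/\sqrt T$.

We have $\xi\le\delta_tr\sqrt T/12$ and $r\sqrt T\ge r^{2/3}$. So at each of these indices, (5.1) gives
$$\delta_{t-1}\ge\delta_t\big(1+r\sqrt T/4\big)\ge\delta_t\exp(r^{2/3}/5).$$
It follows that $1\ge\delta_1\ge\frac\varepsilon4\exp(Tr^{2/3}/10)>1$, a contradiction. ∎

*Proof of Claim 5.3.* Draw $\Gamma$ as in (G3), and obtain $A\Gamma$ in the initial batch. For $x\in\mathcal C(Z_t)$ we can compute, for every row,
$$\hat s_i=\langle a_i,P_{Z_t}x\rangle+\langle\Gamma^\top a_i,\Gamma^\top P_{Z_t}^\perp x\rangle.$$
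Call $x$ *predicted* if $|\hat s_i-\langle a_i,x\rangle|\le\eta$ for all $i$.

To sample at $x$, propose $i$ with probability proportional to $\exp((\hat s_i-b_i)/\eta)$, and read row $i$. Accept with probability
$$\min\Big\{1,\exp\Big(\frac{\langle a_i,x\rangle-\hat s_i}{\eta}-1\Big)\Big\},$$
and otherwise repeat. At a predicted point, each trial succeeds with probability at least $e^{-2}$. The accepted index has law exactly $\pi(x)$, whatever the value of $\Gamma$. Only the accepted row is used by the optimization.

We can thus couple the algorithm with an ideal run that is independent of $\Gamma$, so that the two agree until the first unpredicted point. Apply (G3) with $t=\eta/r$ to the $TN$ points of the ideal run and all $n$ rows. All these points are predicted, except with probability $1/20$.

The expected number of reads before the first unpredicted point is at most $e^2TN$. Stopping after $20e^2TN$ reads adds failure probability at most $1/20$. ∎

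## 6 Bounds for Higher-Order Methods

The next lemma reduces higher-order queries to the two basic ones, for any matrix.

**Lemma 6.1.** *There is an absolute constant $C_1$ with the following property. Let $k\ge1$, $d\ge2$, $\delta\in(0,1)$ and $n\ge(d^k/\delta)^{C_1}$. Given $w\in\mathbb R^n$, one can produce a $k$-linear form that is $\delta$-accurate for $w$ with probability $1-O(n^{-1/20})$. This takes one batch of $O(\log n)$ evaluation queries and at most $n^{3/4}$ row reads.*

We first use the lemma to finish the main theorems.

*Proof of Theorem 1.2, lower bound.* Item 2 is simulated by Lemma 6.1.

For item 3, apply the lemma with order 2 and accuracy $1/3$. Adding $J$ gives a matrix $\tilde H$ with $\frac23H\preceq\tilde H\preceq\frac43H$. Starting from $x=0$, iterate
$$x\leftarrow x+\tilde H^{-1}(g-Hx).$$
The eigenvalues of $\tilde H^{-1}H$ lie in $[3/4,3/2]$, so each step at least halves the error in the $H$-norm. Each step uses one evaluation query and one gradient query.

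Suppose the method takes $I\le c'd^{1/4}/(L+\log n)$ iterations, for a small constant $c'$. Its simulation uses $Q=O(I(L+\log n))$ evaluation queries, so $Q^4\le cd$. It uses $O(I(n^{3/4}+L))\le n^{9/10}$ gradient queries. All simulated answers are valid with probability $1-O(In^{-1/20})=1-o(1)$. Theorem 4.1 with $R=Q$ shows that the method succeeds with probability at most $1/10+o(1)$ on some instance. ∎

The same simulation applies to Newton systems of the linear program $\min\{t:-t\mathbf 1\le Ax-b\le t\mathbf 1\}$. Queries to its constraint matrix reduce directly to queries to $A$.

*Proof of Theorems 1.1(b) and 1.2, upper bounds.* We assume that $A$ has full column rank and no zero rows. Otherwise, use pseudo-inverses and omit the zero rows from the preconditioning.

For positive weights $w$, put $\ell_i(w)=a_i^\top(A^\top\mathrm{diag}(w)A)^{-1}a_i$. Then $w_i\ell_i(w)\le1$ and $\sum_iw_i\ell_i(w)=d$. Moreover, $\log\ell_i$ is convex in $w$ [CCLY19].

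Lemma 6.1 gives a $1/3$-accurate approximation $\tilde H$ of $A^\top\mathrm{diag}(w)A$. Evaluating $A\tilde H^{-1/2}\Gamma$, with $O(\log n)$ columns in $\Gamma$, gives estimates $\tilde\ell_i(w)\in[\ell_i(w),4\ell_i(w)]$ for all $i$ with high probability.

Start from $w^{(1)}_i=1/n$, and set $w^{(t+1)}_i=w^{(t)}_i\tilde\ell_i(w^{(t)})$ for $t\le m=\lceil\log4n\rceil$. Each iterate has entries at most 4 and sum at most $4d$. Their average $\bar w$ over $t\le m$ satisfies
$$\log\ell_i(\bar w)\le\frac1m\log\frac{w_i^{(m+1)}}{w_i^{(1)}}\le1.$$
With $H=A^\top\mathrm{diag}(\bar w)A$, this gives $\|Ah\|_\infty\le\sqrt e\,\|h\|_H$ for all $h$. Also $\sum_i\bar w_iy_i^2\le4d\|y\|_\infty^2$ for all $y$.

Let $x^\star$ minimize $F$, with value $F^\star$. Apply Lemma 6.1 to $[A\ b]$ with weights $\bar w$. We obtain a $1/3$-accurate $\tilde H$ for $H$, and a point $x_0$ whose weighted squared residual is at most twice the minimum. Therefore
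$$\|x^\star-x_0\|_H\le5\sqrt d\,F^\star,\qquad F^\star\le F(x_0)\le10\sqrt d\,F^\star.$$
If $F(x_0)=0$ we are done. Otherwise one of $O(\log d)$ guesses $\rho$ lies in $[F^\star,2F^\star]$.

For each guess, substitute $x=x_0+6\sqrt d\,\rho\,\tilde H^{-1/2}h$ and divide the residuals by $13\sqrt d\,\rho$. The new rows have norm at most 1. For the correct guess, $x^\star$ corresponds to a point of the unit ball. Theorem 5.1, with $\varepsilon=1/(26\sqrt d)$ and $r=\varepsilon^{3/4}$, then returns $x$ with $F(x)\le F^\star+\rho/2\le2F^\star$. Evaluate all the candidates and output the best.

This uses $\tilde O(d^{1/4})$ evaluation queries and $O(n^{3/4}\log n)$ row reads. So it fits within the budget of Theorem 1.1, and within $\tilde O(d^{1/4})$ iterations of the kind in Theorem 1.2. ∎

*Proof of Lemma 6.1.* Put $u_i=|w_i|^{1/k}a_i$. For $U\subseteq[n]$, let $N_U(h)=\sum_{i\in U}|\langle u_i,h\rangle|^k$. Then $N_U^{1/k}$ is a norm modulo its kernel. By Auerbach's lemma, it has a basis of at most $d$ unit vectors $h_j$ in which every vector of norm at most 1 has coefficients in $[-1,1]$.

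Define
$$t_i(U)=\sup_h\frac{|\langle u_i,h\rangle|^k}{N_U(h)},$$
with $0/0=0$. For $i\in U$, the basis gives $t_i(U)\le d^{k-1}\sum_j|\langle u_i,h_j\rangle|^k$. Summing,
$$\sum_{i\in U}t_i(U)\le d^k.\tag{6.1}$$

**Bounding the influence of each row.** Read a uniformly random set $U$ of $m=\lceil\sqrt n\rceil$ rows, and put $s_i=\min\{1,t_i(U)\}$. Then $t_i([n])\le s_i$.

For $i\notin U$ we have $s_i\le2t_i(U\cup\{i\})$. If $i$ is uniform outside $U$, then it is a uniform element of the set $U\cup\{i\}$. So (6.1) gives
$$\mathbb E\sum_is_i\le m+\frac{2nd^k}{m+1}\le4\sqrt n\,d^k.$$

**Estimating these bounds.** One evaluation query, at a Gaussian vector orthogonal to the sampled $u_i$, identifies almost surely all $u_i$ outside their span. These have $s_i=1$.

For the others, $t_i(U)^{1/k}$ is within a factor $\sqrt d$ of $(\sum_j\langle u_i,h_j\rangle^2)^{1/2}$, where the $h_j$ form the basis for $U$. By (G3), $O(\log n)$ evaluation queries at Gaussian combinations of the $h_j$ estimate all these quantities within a factor 2, with probability $1-1/n$. One batch thus gives numbers $\hat s_i$ with $s_i\le\hat s_i\le(4d)^ks_i$.

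**Sampling.** Let $\Lambda=n^{1/10}d^{2k}/\delta^2$. Read each row independently with probability $\pi_i=\min\{1,\Lambda\hat s_i\}$, and output
$$\mathcal T=\sum_{i\text{ read in this step}}\frac{w_i}{\pi_i}\,a_i^{\otimes k}.$$
By Markov's inequality, except with probability $O(n^{-1/20})$ this step reads at most $4^{k+1}d^{4k}\delta^{-2}n^{13/20}$ rows. For large $C_1$, this number plus $m$ is at most $n^{3/4}$. We abort if the budget is exceeded.

To check accuracy, now let $h_j$ be the basis for $N_{[n]}$. Fix a tuple $(j_1,\dots,j_k)$, and put $X_i=w_i\prod_l\langle a_i,h_{j_l}\rangle$. Then $|X_i|\le t_i([n])\le\hat s_i$, and Hölder's inequality gives $\sum_i|X_i|\le1$. So $\mathcal T[h_{j_1},\dots,h_{j_k}]$ has mean $\sum_iX_i$ and variance at most $1/\Lambda$.

The absolute errors, summed over at most $d^k$ tuples, therefore have expectation at most $d^k/\sqrt\Lambda=\delta n^{-1/20}$. This sum bounds the error at every $h$ with $N_{[n]}(h)\le1$. Markov's inequality and homogeneity complete the proof. ∎
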